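\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\newcommand*{\eps}{\varepsilon}
\renewcommand*{\ge}{\geqslant}
\renewcommand*{\le}{\leqslant}
\newcommand*{\bigO}{\mathcal{O}}
\newcommand*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title[New bounds for the $\chi$-Ramsey problem]{New upper and lower bounds for the $\chi$-Ramsey problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(n)$ be the maximum chromatic number of a triangle-free graph on $n$ vertices. By results of Hefty, Horn, King, and Pfender and of Davies and Illingworth, the ratio $f(n)/\sqrt{n/\log n}$ lies between $1-o(1)$ and $2+o(1)$.

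We improve both constants, to $2/\sqrt e\approx1.21$ and $\sqrt{8/e}\approx1.72$ respectively, which reduces the gap from a factor $2$ to a factor $\sqrt2$. The upper bound holds for the list chromatic number with the same constant. We also improve both bounds in terms of the number of edges.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How many colours can a triangle-free graph need if it has only $n$ vertices, or only $m$ edges? This question of Erd\H{o}s~\cite{Erd67} is a colouring counterpart of the problem of estimating the Ramsey number $R(3,t)$. Write $f(n)$ for the answer in terms of vertices. Work of Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS80}, Erd\H{o}s and Hajnal~\cite{EH85}, and Kim~\cite{Kim95} shows that $f(n)$ has order $\sqrt{n/\log n}$. In terms of edges the order is $m^{1/3}/(\log m)^{2/3}$, with the upper bound due to Poljak and Tuza~\cite{PT94}. In both cases the leading constant is unknown.

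Shearer's theorem~\cite{She83} provides an independent set of size $(1/\sqrt2-o(1))\sqrt{n\log n}$ in every $n$-vertex triangle-free graph, and using such sets greedily as colour classes gives $f(n)\le(2\sqrt2+o(1))\sqrt{n/\log n}$. Davies and Illingworth~\cite{DI22} combined the removal of large neighbourhoods with Molloy's theorem~\cite{Mol19} to prove that
\[
f(n)\le(2+o(1))\sqrt{n/\log n}.
\]
They also found the order of magnitude for the list chromatic number, with constant $4\sqrt2$. This becomes $4$ if one inserts the later colour-degree theorem of Anderson, Bernshteyn, and Dhawan~\cite{ABD} into their argument. For the fractional chromatic number, Martinsson and Steiner~\cite{MS25} obtained the constant $\sqrt2$, as conjectured by Cames van Batenburg, de Joannis de Verclos, Kang, and Pirot~\cite{CdKP20}. To our knowledge, the constant $2$ for the chromatic number has not been improved.

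The best lower bounds have come from Ramsey constructions through the inequality $\chi(G)\ge|G|/\alpha(G)$. The triangle-free process~\cite{BK21,FGM20} gives the constant $1/\sqrt2$. Following an improvement by Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS25}, Hefty, Horn, King, and Pfender~\cite{HHKP25} constructed triangle-free graphs with independence number at most $(1+o(1))\sqrt{n\log n}$, so that
\[
f(n)\ge(1-o(1))\sqrt{n/\log n}.
\]

\subsection{Definitions}

Graphs are finite and simple, and logarithms are natural. We write $|G|$ for the number of vertices of $G$ and $N(v)$ for the neighbourhood of $v$, with a subscript when the graph needs to be specified. If $w$ is a real function on vertices and $S$ is a set of vertices, then $w(S)=\sum_{v\in S}w(v)$.

Suppose that each vertex of $G$ has a finite list of colours. To \emph{colour} a set of vertices from these lists is to give each of them a colour from its own list, with adjacent vertices receiving different colours. We call $G$ \emph{$(k,\eps)$-choosable} if, whenever all lists have size at least $k$, it is possible to colour all but at most $\eps|G|$ vertices. The \emph{list chromatic number} $\chi_\ell(G)$ is the least integer $k$ for which $G$ is $(k,0)$-choosable. Taking identical lists shows that $\chi(G)\le\chi_\ell(G)$.

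\subsection{Results}

Our main result lowers the upper bounds for ordinary colouring and extends them to list colouring without loss. Table~\ref{table} compares the constants.

\begin{theorem}\label{thm:upper}
Every triangle-free graph $G$ on $n$ vertices satisfies
\[
\chi_\ell(G)\le\Bigl(\sqrt{8/e}+o(1)\Bigr)\sqrt{\frac n{\log n}}\qquad\text{as }n\to\infty.
\]
Every triangle-free graph $G$ with at most $m$ edges satisfies
\[
\chi_\ell(G)\le\biggl(\Bigl(\frac{243}{4e}\Bigr)^{1/3}+o(1)\biggr)\frac{m^{1/3}}{(\log m)^{2/3}}\qquad\text{as }m\to\infty.
\]
\end{theorem}

\begin{table}
\centering
\caption{Leading constants for triangle-free graphs. Starred entries are routine consequences of the cited work.}\label{table}
\begin{tabular}{lllll}
\toprule
Given & Bound & \multicolumn{2}{l}{Previous constant} & This work\\
\midrule
$n$ & upper, $\chi$ & $2$ & \cite{DI22} & $\sqrt{8/e}\approx1.72$\\
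 & upper, $\chi_\ell$ & $4^*$ & \cite{ABD,DI22} & $\sqrt{8/e}\approx1.72$\\
 & lower, $\chi$ & $1$ & \cite{HHKP25} & $2/\sqrt e\approx1.21$\\
\midrule
$m$ & upper, $\chi$ & $3^{5/3}\approx6.24$ & \cite{DI22} & $\approx2.82$\\
 & upper, $\chi_\ell$ & $3^{5/3}4^{2/3}\approx15.72^*$ & \cite{ABD,DI22} & $\approx2.82$\\
 & lower, $\chi$ & $(9/2)^{1/3}\approx1.65^*$ & \cite{HHKP25} & $\approx1.77$\\
\bottomrule
\end{tabular}
\end{table}

For the lower bounds we use the construction of Hefty et al.\ at a higher density than is optimal for the Ramsey problem. The independence number then grows, but we show that the large independent sets overlap too much to cover the graph efficiently.

\begin{theorem}\label{thm:lower}
There are triangle-free graphs $G$ on $n$ vertices with
\[
\chi(G)\ge\Bigl(\frac2{\sqrt e}-o(1)\Bigr)\sqrt{\frac n{\log n}}\qquad\text{as }n\to\infty.
\]
There are triangle-free graphs $G$ with at most $m$ edges and
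\[
\chi(G)\ge\biggl(\Bigl(\frac{243}{16e}\Bigr)^{1/3}-o(1)\biggr)\frac{m^{1/3}}{(\log m)^{2/3}}\qquad\text{as }m\to\infty.
\]
\end{theorem}

An argument of Gimbel and Thomassen~\cite{GT00} converts the upper bound for edges into one for genus. The constant below is about $4.47$. Those in~\cite{DI22} are about $9.91$ for $\chi$ and $39.62$ for $\chi_\ell$.

\begin{corollary}\label{cor:genus}
If a triangle-free graph $G$ has orientable genus at most $g$ or non-orientable genus at most $2g$, then $\chi_\ell(G)\le((243/e)^{1/3}+o(1))g^{1/3}/(\log g)^{2/3}$ as $g\to\infty$.
\end{corollary}

Section~\ref{sec:ideas} explains where the constants come from and collects our tools. The proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:further} discusses the remaining gap.

\section{Proof Ideas and Tools}\label{sec:ideas}

We begin with a heuristic. Let $G$ be triangle-free and $d$-regular on $n$ vertices, where $d$ has order $\sqrt{n\log n}$. Use the neighbourhoods of $s$ random vertices as colour classes. Each vertex stays uncoloured with probability about $e^{-sd/n}$. If the degrees shrink by the same factor, then Molloy's theorem completes the colouring, and the total number of colours is about
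\begin{equation}\label{eq:heuristic}
s+\frac{2de^{-sd/n}}{\log n}\le s+\frac{2n}{es\log n}.
\end{equation}
The minimum of the right-hand side is $\sqrt{8/e}\sqrt{n/\log n}$. Random neighbourhoods have been used before for fractional colouring~\cite{CdKP20,DI22,KP18,MS25}, where only the probability of covering each vertex matters. For a proper colouring there are two obstacles.

The first is that $G$ need not be regular. A vertex of large degree whose neighbours have small degree keeps most of them, so the maximum degree need not fall far enough. We therefore track a weighted degree, and replace Molloy's theorem by repeated sampling from the following distribution~\cite[Thm.~2.1]{MS25}. Repeated sampling from a different distribution was used by Brada\v{c}, Fox, Steiner, Sudakov, and Zhang~\cite{BFSSZ26} to colour degenerate triangle-free graphs.

Let $\varphi(x)=(x\log x-x+1)/(x-1)^2$, extended continuously to $[0,\infty)$. This function is convex and decreasing, and $\varphi(x)=(1-o(1))(\log x)/x$ as $x\to\infty$.

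\begin{theorem}[Martinsson--Steiner]\label{thm:MS}
For every triangle-free graph $G$ and every $w\colon V(G)\to(0,\infty)$, there is a random independent set $I$ of $G$ such that $\Pr(v\in I)\ge\varphi\bigl(w(N(v))/w(v)\bigr)$ for all $v\in V(G)$.
\end{theorem}

The second obstacle is that the degrees need not be concentrated. In a disjoint union of copies of $K_{d,d}$, each vertex loses either all of its neighbours or none. We deal with this by setting aside the edges in dense bipartite pieces. Before each application of Theorem~\ref{thm:MS} we discard a random side of every piece, as in the usual proof of Hansel's lemma~\cite{Han64}. This destroys the edges that were set aside. It costs almost nothing, because keeping a constant proportion $q$ of the vertices replaces $\varphi(d)$ by $q\varphi(qd)=(1-o(1))\varphi(d)$. The outcome is the following statement, in which $\nu(x)$ should be read as the expected number of times that $N(x)$ is used as a colour class.

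\begin{proposition}\label{prop:main}
Fix $K\ge1$ and $\eps\in(0,1)$, and let $\lambda$ be sufficiently large. Let $G$ be a triangle-free graph with at most $\lambda^3$ vertices and maximum degree at most $K\lambda$. Suppose that $\nu\colon V(G)\to[0,K/\lambda]$ and $w\colon V(G)\to[1,K]$ satisfy
\begin{equation}\label{eq:condition}
\sum_{u\in N(v)}w(u)e^{-\nu(N(u))}\le\lambda w(v)\qquad\text{for all }v\in V(G).
\end{equation}
Then $G$ is $(k,\eps)$-choosable for $k=(1+\eps)\bigl(\nu(V(G))+\lambda/\log\lambda\bigr)$.
\end{proposition}

Vertices of very small degree, and the few vertices left uncoloured, are handled by the next two results~\cite{Mol19,DI22}. Their constants do not affect ours.

\begin{theorem}[Molloy]\label{thm:Molloy}
Triangle-free graphs $G$ of maximum degree at most $\Delta$ satisfy $\chi_\ell(G)\le(1+o(1))\Delta/\log\Delta$ as $\Delta\to\infty$.
\end{theorem}

\begin{theorem}[Davies--Illingworth]\label{thm:DI}
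For large $n$, triangle-free graphs $G$ with at most $n$ vertices satisfy $\chi_\ell(G)\le6\sqrt{n/\log n}$.
\end{theorem}

The lower bound reverses the heuristic. We show that in a version of the graph of Hefty et al.\ with degrees about $d$, every independent set substantially larger than $(n\log n)/d$ is almost contained in one of a small family of sets that behave like neighbourhoods. Any $s$ of these sets miss about $ne^{-sd/n}$ vertices or more. Hence every colouring uses, for some $s$, at least about $s+de^{-sd/n}/\log n$ colours. This differs from the left-hand side of~\eqref{eq:heuristic} only by a factor $2$ in the second term.

We use Chernoff's bounds in the following form (see~\cite[Ch.~2]{JLR00}). If $Y$ is a sum of independent random variables with values in $[0,1]$ and $\mu=\E Y$, then for $0<\delta\le1$ and $t>0$,
\begin{equation}\label{eq:chernoff}
\Pr(|Y-\mu|\ge\delta\mu)\le2e^{-\delta^2\mu/3},\qquad \Pr(Y\ge t)\le(e\mu/t)^t.
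\end{equation}
In particular, $\Pr(Y\ge t)\le e^{-t}$ when $t\ge8\mu$. One consequence is that the colours can be divided between several tasks, a device also used in~\cite{CdKP20,DI22}.

\begin{lemma}\label{lem:split}
Fix $\delta>0$ and $r\in\mathbb N$, let $\lambda$ be sufficiently large, and let $k_1,\dots,k_r\ge\sqrt\lambda$. Given at most $\lambda^3$ lists, each of size at least $(1+\delta)\sum_ik_i$, the colours can be partitioned into $r$ palettes so that every list has at least $k_i$ colours in the $i$th palette for each $i$.
\end{lemma}

\begin{proof}
Put each colour independently into the $i$th palette with probability $k_i/\sum_jk_j$. By~\eqref{eq:chernoff}, the probability that some requirement fails is at most $r\lambda^3\exp(-\Omega(\sqrt\lambda))<1$.
\end{proof}

Our last tool is a variance bound of Efron--Stein type.

\begin{lemma}\label{lem:var}
Let $X$ be a finite set and $w\colon X\to[0,\infty)$. If finitely many random subsets $I_c\subseteq X$ are chosen independently, then
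\[
\Var w\Bigl(X\setminus\bigcup_cI_c\Bigr)\le\sum_c\E\bigl[w(I_c)^2\bigr].
\]
\end{lemma}

\begin{proof}
Take $u,u'\in X$, possibly equal. Let $x_c=\Pr(u,u'\notin I_c)$ and $y_c=\Pr(u\notin I_c)\Pr(u'\notin I_c)$, so that $x_c-y_c\le\Pr(u,u'\in I_c)$. The indicators of the events that $u$ and $u'$ are uncovered have covariance $\prod_cx_c-\prod_cy_c$. By telescoping, this is at most $\sum_c\Pr(u,u'\in I_c)$. Multiply by $w(u)w(u')$ and sum over $u$ and $u'$.
\end{proof}

\section{The Proofs}\label{sec:proofs}

\subsection{The upper bounds}

We first set aside the dense bipartite pieces. Part~(i) of the next lemma says that the remaining graph $F$ meets few four-cycles. Part~(ii) says that only the edges of $F$ need to be counted when we sample independent sets of $G$.

\begin{lemma}\label{lem:dense}
Fix $K\ge1$ and $\gamma,\eta\in(0,1)$, and let $\lambda$ be sufficiently large. Let $G$ be a triangle-free graph on $n\le\lambda^3$ vertices with maximum degree at most $K\lambda$, and let $w\colon V(G)\to(0,\infty)$. There are a spanning subgraph $F$ and a set $V_0$ of at least $(1-\eta)n$ vertices with the following properties.
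\begin{enumerate}[(i)]
\item $\sum_{v,x\in V(G)}|N_F(v)\cap N_G(x)|^2\le2K^2\eta\lambda^3n$.
\item Suppose that $S\subseteq V_0$ and $\Lambda\in[\gamma\lambda,2\lambda]$ satisfy $w(N_F(v)\cap S)\le\Lambda w(v)$ for all $v\in S$. Then there is a random set $I\subseteq S$, independent in $G$, such that
\[
\Pr(v\in I)\ge(1-\gamma)\frac{\log\lambda}\Lambda\qquad\text{for all }v\in S,
\]
and such that $|I\cap N_G(v)|\le\eta\lambda$ always holds for all $v\in V(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F=G$. As long as there are disjoint independent sets $A,B$ of $G$ joined by more than $\eta\lambda(|A|+|B|)$ edges of $F$, record the pair $(A,B)$ and delete all of these edges from $F$. Since $G$ has at most $K\lambda n$ edges, the sum of $|A|+|B|$ over the recorded pairs is at most $Kn/\eta$. Let $r(v)$ be the number of recorded pairs with $v\in A\cup B$. Put $r=\lceil K/\eta^2\rceil$ and $V_0=\{v:r(v)\le r\}$. Then $|V_0|\ge(1-\eta)n$.

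The sum in~(i) counts quadruples $(v,x,u,u')$ with $xu,xu'\in E(G)$ and $vu,vu'\in E(F)$. There are at most $K\lambda n$ choices for $(x,u')$. As $G$ is triangle-free, $N_G(x)$ and $N_G(u')$ are disjoint independent sets, and $uv$ is an edge of $F$ between them. The deletion process has stopped, so there are at most $2K\eta\lambda^2$ choices for $(u,v)$. This proves~(i).

For~(ii), let $R$ contain each vertex independently with probability $\eta/(8K)$. Toss a fair coin for each recorded pair to select one of its two sides, and toss $r-r(v)$ further fair coins for each $v\in S$. Let $U$ consist of those $v\in S\cap R$ that lie on the selected side of every pair containing them and whose own coins all show heads. Each $v\in S$ belongs to $U$ with probability $q=2^{-r}\eta/(8K)$, which does not depend on $\lambda$.

Consider an edge $uv$ of $G[S]$. If $uv\notin E(F)$, then $u$ and $v$ are on opposite sides of a recorded pair, and so are never both in $U$. If $uv\in E(F)$, then no recorded pair contains both: they cannot be on the same side because the sides are independent, nor on opposite sides because $uv$ was not deleted. In this case the events $u\in U$ and $v\in U$ are independent. Hence, for $v\in S$,
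\[
\E\bigl[w(N_G(v)\cap U)\bigm|v\in U\bigr]=q\,w(N_F(v)\cap S)\le q\Lambda w(v).
\]
Given $U$, draw $I$ by applying Theorem~\ref{thm:MS} to $G[U]$ and $w$. Jensen's inequality gives
\[
\Pr(v\in I)\ge q\varphi(q\Lambda)=(1-o(1))\frac{\log\lambda}\Lambda.
\]
Finally, replace $I$ by the empty set if some vertex has more than $\eta\lambda$ neighbours in $R$. By~\eqref{eq:chernoff} this happens with probability at most $\lambda^3e^{-\eta\lambda}=o(1/\lambda)$, and~(ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Write $V=V(G)$ and $n=|V|$, and define the constants
\[
\gamma=\frac\eps{10},\qquad J=\Bigl\lceil\frac1\gamma\log\frac1\gamma\Bigr\rceil,\qquad\beta=\frac1{J^2},\qquad\eta=\frac{\gamma\beta^2}{3(J+1)K^5}.
\]
Take $F$ and $V_0$ from Lemma~\ref{lem:dense}, and set
\[
s=\bigl\lceil\nu(V)+\sqrt\lambda\bigr\rceil,\qquad\lambda_j=\bigl(e^{-\gamma j}+(j+1)\beta\bigr)\lambda,\qquad k_j=\biggl\lceil\frac{\gamma\lambda_j}{(1-\gamma)\log\lambda}\biggr\rceil.
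\]
For $0\le j<J$ we have $\lambda_j\in[\gamma\lambda,2\lambda]$. Since $1/(1-e^{-\gamma})\le1/\gamma+1$, we also have $\sum_{j<J}\lambda_j\le(1/\gamma+2)\lambda$. Therefore, for large $\lambda$,
\[
s+\sum_{j<J}k_j\le(1+4\gamma)\Bigl(\nu(V)+\frac\lambda{\log\lambda}\Bigr)\le\frac k{1+\gamma}.
\]
Consider any lists of size at least $k$. By Lemma~\ref{lem:split}, after shortening the lists we may assume that there are disjoint palettes $C_*,C_0,\dots,C_{J-1}$ such that every list has exactly $s$ colours in $C_*$ and exactly $k_j$ in $C_j$.

We use one palette in each round. A round starts with a set $S$ of active vertices and a distribution on independent sets of $G[S]$. For each colour $c$ of the palette we draw a set from this distribution, independently for different colours, and let $I_c$ consist of the vertices of this set that have $c$ on their list. Each vertex of $\bigcup_cI_c$ receives a colour $c$ for which it lies in $I_c$. This keeps the partial colouring proper. We write
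\[
S'=S\setminus\bigcup_cI_c\qquad\text{and}\qquad Y_v=w(N_F(v)\cap S').
\]
Some vertices of $S'$ are then abandoned, and the others stay active. We shall ensure that the set $S_j$ of active vertices at the start of round $j$ satisfies
\begin{equation}\label{eq:invariant}
S_j\subseteq V_0\qquad\text{and}\qquad w(N_F(v)\cap S_j)\le\lambda_jw(v)\quad\text{for all }v\in S_j.
\end{equation}

\emph{The opening round.} Take $S=V$ and the palette $C_*$. The distribution returns $N_G(x)$ with probability $\nu(x)/s$ for each $x\in V$, and otherwise returns the empty set. A vertex $u$ lies in $S'$ with probability $(1-\nu(N_G(u))/s)^s\le e^{-\nu(N_G(u))}$, so~\eqref{eq:condition} gives $\E Y_v\le\lambda w(v)$. For any $u,u'\in V$,
\[
\sum_c\Pr(u,u'\in I_c)\le\nu(N_G(u)\cap N_G(u'))\le\frac K\lambda|N_G(u)\cap N_G(u')|.
\]
Applying Lemma~\ref{lem:var} in each $N_F(v)$, and then Lemma~\ref{lem:dense}(i), we obtain
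\[
\sum_{v}\Var Y_v\le\frac{K^3}\lambda\sum_{v,x}|N_F(v)\cap N_G(x)|^2\le2K^5\eta\lambda^2n.
\]
Let $S_0=\{v\in S'\cap V_0:Y_v\le\lambda_0w(v)\}$, which satisfies~\eqref{eq:invariant}. We have $\lambda_0w(v)-\E Y_v\ge\beta\lambda$. By Chebyshev's inequality, the expected number of abandoned vertices is at most $\eta n+2K^5\eta n/\beta^2\le\gamma n/(J+1)$.

\emph{Round $j$, for $0\le j<J$.} Condition on the earlier rounds, and take $S=S_j$ and the palette $C_j$. Use the distribution from Lemma~\ref{lem:dense}(ii) with $\Lambda=\lambda_j$. By deleting vertices from the random set with suitable probabilities, we may assume that it contains each $v\in S_j$ with probability exactly $\gamma/k_j$. Each active vertex then lies in $S'$ with probability $(1-\gamma/k_j)^{k_j}\le e^{-\gamma}$. Thus, for $v\in S_j$,
\[
\E Y_v\le e^{-\gamma}\lambda_jw(v)\le\lambda_{j+1}w(v)-\beta\lambda.
\]
Since $w(I_c\cap N_F(v))\le K\eta\lambda$ always holds, Lemma~\ref{lem:var} gives
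\[
\Var Y_v\le K\eta\lambda\sum_c\E\,w(I_c\cap N_F(v))=K\eta\lambda\gamma\,w(N_F(v)\cap S_j)\le K^3\eta\lambda^2.
\]
Let $S_{j+1}=\{v\in S':Y_v\le\lambda_{j+1}w(v)\}$, which satisfies~\eqref{eq:invariant}. By Chebyshev's inequality, the expected number of vertices abandoned in this round is at most $K^3\eta n/\beta^2\le\gamma n/(J+1)$.

At the end, every uncoloured vertex has been abandoned or lies in $S_J$, and $\E|S_J|\le e^{-\gamma J}n\le\gamma n$. So some outcome leaves at most $2\gamma n\le\eps n$ vertices uncoloured.
\end{proof}

The next lemma deals with vertices of large degree and completes the partial colouring.

\begin{lemma}\label{lem:finish}
For all $M\ge1$ and $\delta\in(0,1)$ there are $K_0\ge1$ and $\eps\in(0,\delta)$ such that the following holds for large $\lambda$. Let $G$ be a triangle-free graph with at most $M\lambda^2/\log\lambda$ vertices, and let $k\ge\lambda/\log\lambda$. If every induced subgraph of $G$ with maximum degree at most $K_0\lambda$ is $(k,\eps)$-choosable, then $\chi_\ell(G)\le(1+6\delta)k$.
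\end{lemma}

\begin{proof}
Put $\eps=\delta^2/(72M)$, $K_0=(M/\delta)\log(1/\eps)$, and $\kappa=\lambda/\log\lambda$. It suffices to colour $G$ from lists of size at least $(1+5\delta)k$. This is at least $(1+\delta)(k+2\delta\kappa)$, so Lemma~\ref{lem:split} gives three palettes that meet every list in at least $k$, $\delta\kappa$, and $\delta\kappa$ colours respectively.

While the current graph has a vertex of degree greater than $K_0\lambda$, remove its neighbourhood. This removes disjoint independent sets $A_1,\dots,A_t$, where $t\le M\kappa/K_0$, and leaves an induced subgraph $G'$ of maximum degree at most $K_0\lambda$. Colour all but at most $\eps|G'|$ vertices of $G'$ from the first palette.

If $t\ge1$, reserve each colour of the second palette for one of $A_1,\dots,A_t$, chosen uniformly and independently. The probability that a vertex of $A_i$ has no colour reserved for $A_i$ on its list is at most $e^{-\delta\kappa/t}\le\eps$. So we can colour all but at most a proportion $\eps$ of $\bigcup_iA_i$.

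At most $2\eps M\lambda^2/\log\lambda$ vertices remain. By Theorem~\ref{thm:DI}, they induce a graph with list chromatic number at most $6\sqrt{2\eps M}\,\kappa=\delta\kappa$, and we colour them from the third palette.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $\delta\in(0,1)$. For the first statement, let $\lambda=\sqrt{n\log n/(2e)}$, so that $n\le3\lambda^2/\log\lambda$ for large $n$. Take $K_0$ and $\eps$ from Lemma~\ref{lem:finish} with $M=3$. On an induced subgraph $G'$ of maximum degree at most $K_0\lambda$, define
\[
\nu(v)=\frac1{e\lambda}\qquad\text{and}\qquad w(v)=\max\Bigl\{1,\frac{\deg_{G'}(v)}\lambda\Bigr\}.
\]
As $ze^{-z/e}\le1$ for all $z\ge0$, every term of the sum in~\eqref{eq:condition} for $G'$ is at most $1$. The sum is therefore at most $\deg_{G'}(v)\le\lambda w(v)$. Proposition~\ref{prop:main} applies to $G'$ with $K=K_0$, and Lemma~\ref{lem:finish} yields
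\[
\chi_\ell(G)\le(1+6\delta)(1+\delta)\Bigl(\frac n{e\lambda}+\frac\lambda{\log\lambda}\Bigr).
\]
Both terms in the last bracket are $(\sqrt{2/e}+o(1))\sqrt{n/\log n}$. Since $\delta$ is arbitrary, the first statement follows.

For the second, let $\lambda=(2m\log m/(3e))^{1/3}$, so that $2m=(e+o(1))\lambda^3/\log\lambda$. We may assume that $G$ has no isolated vertices, and hence that $|G|\le\lambda^3$. Let $G_1$ be induced by the vertices of degree greater than $\delta\lambda$, and $G_2$ by the other vertices. Then $|G_1|\le(3/\delta)\lambda^2/\log\lambda$, while $\chi_\ell(G_2)\le2\delta\lambda/\log\lambda$ by Theorem~\ref{thm:Molloy}.

Take $K_0$ and $\eps$ from Lemma~\ref{lem:finish} with $M=3/\delta$, and let $G'$ be an induced subgraph of $G_1$ of maximum degree at most $K_0\lambda$. With neighbourhoods taken in $G'$, put $d(v)=\max\{|N(v)|,\delta\lambda\}$ and $D(v)=\sum_{u\in N(v)}d(u)$, and define
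\[
\nu(v)=\frac{d(v)}{2e\lambda^2}\qquad\text{and}\qquad w(v)=\sqrt{\frac{d(v)}{\delta\lambda}}\,\max\biggl\{1,\frac{\sqrt{D(v)}}\lambda\biggr\}.
\]
These functions have the ranges required by Proposition~\ref{prop:main} with $K=K_0^{3/2}\delta^{-1/2}$. Since $d(v)\le\deg_G(v)$, we have $\nu(V(G'))\le m/(e\lambda^2)$. Moreover $\nu(N(u))=D(u)/(2e\lambda^2)$, and $ze^{-z^2/(2e)}\le1$ for all $z\ge0$. Together with the Cauchy--Schwarz inequality, this gives
\[
\sum_{u\in N(v)}w(u)e^{-\nu(N(u))}\le\sum_{u\in N(v)}\sqrt{\frac{d(u)}{\delta\lambda}}\le\sqrt{\frac{d(v)D(v)}{\delta\lambda}}\le\lambda w(v).
\]
Proposition~\ref{prop:main} and Lemma~\ref{lem:finish} now bound $\chi_\ell(G_1)$. Giving $G_1$ and $G_2$ separate palettes by Lemma~\ref{lem:split}, we conclude that
\[
\chi_\ell(G)\le(1+\bigO(\delta))\Bigl(\frac m{e\lambda^2}+\frac\lambda{\log\lambda}\Bigr)=(1+\bigO(\delta)+o(1))\frac{9\lambda}{2\log m},
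\]
with absolute implied constants. Finally, $\frac92\bigl(\frac2{3e}\bigr)^{1/3}=\bigl(\frac{243}{4e}\bigr)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
We follow~\cite{GT00,DI22}. Repeatedly delete vertices of degree less than $g^{1/4}$; these can be coloured greedily at the end. If the remaining graph is non-empty, with $n$ vertices and $m$ edges, then $n\le2mg^{-1/4}$. For a triangle-free graph, Euler's formula gives $m\le2n+4g$. Hence $m\le(4+o(1))g$, and Theorem~\ref{thm:upper} applies.
\end{proof}

\subsection{The lower bounds}

Fix a constant $\tau\ge1$, on which implied constants may depend, and set
\[
b=\sqrt{n\log n},\qquad n'=\lceil n/\log^2n\rceil,\qquad p=\frac\tau2\sqrt{\frac{\log n}n}.
\]
Note that $np=\tau b/2$, $bp=(\tau/2)\log n$, and $n'p^2=\bigO(1/\log n)$.

Let $H$ be the union of two independent copies of the binomial random graph $G(n',p)$, on disjoint vertex sets $W_1$ and $W_2$, and write $W=W_1\cup W_2$. Let $V$ be a set of $n$ vertices. Choose uniformly random maps $\pi_i\colon V\to W_i$ for $i=1,2$, independently of each other and of $H$. For $x\in W_i$, put
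\[
\Gamma(x)=\pi_i^{-1}(N_H(x)).
\]
We say that $x$ \emph{closes} every pair of vertices in $\Gamma(x)$. The \emph{projections} of a pair $uv$ are $\pi_1(u)\pi_1(v)$ and $\pi_2(u)\pi_2(v)$. Define a graph $G$ on $V$ by making $uv$ an edge if at least one of its projections is an edge of $H$ and no vertex closes $uv$.

The graph $G$ is triangle-free. Indeed, in a triangle some two edges $uv$ and $uv'$ would be mapped to edges of $H$ by the same $\pi_i$, and then $\pi_i(u)$ would close $vv'$.

This is the construction of Hefty et al.~\cite{HHKP25}, who take $\tau=1$. We use a simpler deletion rule, and unrestricted maps $\pi_i$ as in~\cite{KSSW25}. We also take two ideas from their analysis: grouping the vertices $x$ by the size of $\Gamma(x)\cap I$, and counting sets $I$ by the sizes of their images. What we need beyond their result is a description of all the large independent sets. As usual, `with high probability' means with probability tending to $1$ as $n\to\infty$.

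\begin{proposition}\label{prop:structure}
Fix $\eps\in(0,1)$. With high probability, for every independent set $I$ of $G$ with $|I|\ge(1+\eps)b/\tau$ there are $x_1\in W_1$ and $x_2\in W_2$ such that $|I\setminus(\Gamma(x_1)\cup\Gamma(x_2))|\le\eps b$.
\end{proposition}

We prepare for the proof with three lemmas. All error terms in them are uniform over the sets concerned.

\begin{lemma}\label{lem:typical}
The following hold with high probability.
\begin{enumerate}[(a)]
\item Every fibre of $\pi_1$ and $\pi_2$ has size at most $8\log^2n$. Every $x\in W$ has $\deg_H(x)=(1+o(1))n'p$ and $|\Gamma(x)|=(1+o(1))\tau b/2$.
\item Distinct $x,y\in W$ satisfy $|\Gamma(x)\cap\Gamma(y)|\le\log^4n$.
\item For all $X,T\subseteq W$ with $|T|\le6\tau b$,
\[
\sum_{x\in X}|N_H(x)\cap T|=\bigO\bigl((|X|+b)\log n\bigr).
\]
\item For every integer $s\le3n/b$ and all $Y_1\subseteq W_1$ and $Y_2\subseteq W_2$ of size at most $s$, at least $(e^{-2ps}-o(1))n$ vertices of $V$ lie outside $\bigcup_{x\in Y_1\cup Y_2}\Gamma(x)$.
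\end{enumerate}
\end{lemma}

\begin{proof}
Reveal $H$ first and then the maps. Each quantity in~(a) is binomial at the stage when it is revealed, so~(a) follows from~\eqref{eq:chernoff} and a union bound. In the same way, no two vertices of $H$ have more than $\log n$ common neighbours, since the mean is $\bigO(1/\log n)$. With~(a), this gives~(b) when $x$ and $y$ lie in the same $W_i$. Otherwise, given $H$ with degrees as in~(a), the variable $|\Gamma(x)\cap\Gamma(y)|$ is binomial with mean $\bigO(np^2)=\bigO(\log n)$, and~\eqref{eq:chernoff} applies again.

The sum in~(c) is at most twice the number of edges with one end in $X$ and the other in $T$. This number is binomial with mean at most $p|X||T|=\bigO(|X|\log n)$. For a large constant $C$, it exceeds $C(|X|+b)\log n$ with probability at most $n^{-C(|X|+b)}$. There are at most $n^{|X|+6\tau b}$ pairs $(X,T)$ with a given value of $|X|$, so a union bound proves~(c).

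In~(d) we may assume that $|Y_1|=|Y_2|=s$. Note that $ps=\bigO(1)$. Let $U_i$ be the set of vertices of $W_i\setminus Y_i$ with no neighbour in $Y_i$. Its size is binomial with mean $(e^{-ps}-o(1))n'$. Given $H$, the size of $\pi_1^{-1}(U_1)\cap\pi_2^{-1}(U_2)$ is binomial with mean $n|U_1||U_2|/(n')^2$. By~\eqref{eq:chernoff} with $\delta=1/\log n$, this size is $(e^{-2ps}-o(1))n$ except with probability $\exp(-\Omega(n/\log^4n))$. There are only $\exp(\bigO(b))$ choices of $(Y_1,Y_2)$.
\end{proof}

Call $I\subseteq V$ \emph{small} if $1\le|I|\le3\tau b$. There are $\exp(\bigO(b\log n))$ small sets. For a small set $I$, write
\[
a_x=|\Gamma(x)\cap I|\qquad\text{and}\qquad X(I)=\{x\in W:a_x\ge\sqrt n\}.
\]
An edge of $H$ is \emph{lost} for $I$ if it is a projection of a pair in $I$ that is closed by some vertex outside $X(I)$. Put $M=b\log n/\sqrt{\log\log n}$.

\begin{lemma}\label{lem:closed}
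There is a constant $C$ such that, with high probability, every small set $I$ has the following properties.
\begin{enumerate}[(i)]
\item $|X(I)|\le C\sqrt{\log n}$, and every $X\subseteq X(I)$ satisfies
\[
\sum_{x\in X}a_x\le\Bigl|I\cap\bigcup_{x\in X}\Gamma(x)\Bigr|+o(b).
\]
\item The vertices outside $X(I)$ close at most $Cb\sqrt n$ pairs in $I$.
\item At most $M$ edges of $H$ are lost for $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\pi_1(I)\cup\pi_2(I)$, and suppose first that the conclusions of Lemma~\ref{lem:typical} hold. Let $\Sigma$ be the sum of those $a_x$ that exceed $n^{0.1}$. It has at most $\Sigma n^{-0.1}$ terms, so~(a) and~(c) give $\Sigma=\bigO((\Sigma n^{-0.1}+b)\log^3n)$. Hence $\Sigma=\bigO(b\log^3n)$. It follows that the vertices with $n^{0.1}<a_x\le n^{0.4}$ close at most $n^{0.4}\Sigma=o(n)$ pairs in $I$, and that at most $n^{0.11}$ vertices have $a_x>n^{0.4}$. By~(b) and inclusion--exclusion, the inequality displayed in~(i) holds for every set $X$ of vertices with $a_x>n^{0.4}$, with error at most $n^{0.22}\log^4n$. In particular these $a_x$ sum to $\bigO(b)$. This proves~(i), and shows that the vertices with $n^{0.4}<a_x<\sqrt n$ close $\bigO(b\sqrt n)$ pairs in $I$.

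For~(ii) it remains to consider the vertices with $a_x\le n^{0.1}$. Here we condition only on maps $\pi_1,\pi_2$ whose fibres are as in~(a), and we fix $I$. There are $\bigO(b\log^2n)$ pairs of $I$ inside fibres, and the vertices $x\in T$ with $a_x\le n^{0.1}$ close $\bigO(bn^{0.2})$ pairs in $I$. For $x\in W_i\setminus T$, let $Q_x$ be the minimum of $n^{0.2}$ and the number of pairs in $\Gamma(x)\cap I$ with distinct images under $\pi_i$. The variables $Q_x$ are independent, and their means sum to at most $2n'p^2|I|^2=\bigO(n)=o(b\sqrt n)$. Applying~\eqref{eq:chernoff} to $\sum_xQ_x/n^{0.2}$ gives $\Pr(\sum_xQ_x\ge b\sqrt n)\le\exp(-n^{0.8})$. A union bound over $I$ proves~(ii).

For~(iii), condition on the maps, and fix a small set $I$ and a set $X\subseteq W$ of size at most $C\sqrt{\log n}$. Let $\mathcal B$ be the event that the vertices outside $X$ close at most $Cb\sqrt n$ pairs in $I$, and that more than $M$ edges of $H$ are projections of these pairs. Mark each pair of vertices of $W$ with probability $1/2$, independently of everything else. Let $Z$ be the set of marked projections of those pairs in $I$ that are closed by a vertex outside $X$ using only unmarked edges of $H$. Let $\mathcal B'$ be the event that $|Z|\le2Cb\sqrt n$ and that $Z$ contains at least $M/16$ edges of $H$.

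Fix an outcome of $H$ in $\mathcal B$. Each edge counted in $\mathcal B$ is a projection of a pair $uv$ closed by some $x\in W_j\setminus X$. The closure is witnessed by the edges $x\pi_j(u)$ and $x\pi_j(v)$, and neither of them is a projection of $uv$, because $H$ has no loops. So each counted edge lies in $Z$ with probability at least $1/8$. By averaging, with probability at least $1/16$ at least a sixteenth of these edges lie in $Z$. Thus $\Pr(\mathcal B')\ge\Pr(\mathcal B)/16$.

On the other hand, $Z$ is determined by the marks and the unmarked edges. Given these, the members of $Z$ are edges of $H$ independently with probability $p$. By~\eqref{eq:chernoff},
\[
\Pr(\mathcal B)\le16\Bigl(\frac{32eCb\sqrt n\,p}M\Bigr)^{M/16}=\exp\Bigl(-\Omega\bigl(b\log n\sqrt{\log\log n}\bigr)\Bigr).
\]
There are $\exp(\bigO(b\log n))$ choices of $(I,X)$, so with high probability none of the events $\mathcal B$ occurs. Taking $X=X(I)$ and using~(i) and~(ii) proves~(iii).
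\end{proof}

For a small set $I$ and a family $\mathcal F$ of subsets of $I$, consider the pairs in $I$ that lie in no member of $\mathcal F$. Let $P(I,\mathcal F)$ be the set of their projections that consist of two distinct vertices. Let $P(I)$ be this set for the family $\mathcal F=\{\Gamma(x)\cap I:x\in X(I)\}$, and put
\[
z(I)=|\pi_1(I)|+|\pi_2(I)|-|I|.
\]

\begin{lemma}\label{lem:free}
With high probability, every small independent set $I$ of $G$ satisfies $|P(I)|\le z(I)b/\tau+o(b^2)$.
\end{lemma}

\begin{proof}
If $I$ is independent in $G$, then every edge of $H$ in $P(I)$ is lost for $I$. By Lemma~\ref{lem:closed}, it therefore suffices to prove the following for each fixed $\xi>0$. With high probability, there are no small set $I$ and family $\mathcal F$ of at most $C\sqrt{\log n}$ subsets of $I$ such that $P=P(I,\mathcal F)$ satisfies
\begin{equation}\label{eq:bad}
|P|\ge z(I)b/\tau+\xi b^2\qquad\text{and}\qquad|P\cap E(H)|\le M.
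\end{equation}

Fix positive integers $t_1,t_2\le k\le3\tau b$, and let $z=t_1+t_2-k$. A given $k$-set $I$ has $|\pi_i(I)|=t_i$ with probability at most
\[
\binom{n'}{t_i}\Bigl(\frac{t_i}{n'}\Bigr)^k\le e^{t_i}\Bigl(\frac{3\tau b}{n'}\Bigr)^{k-t_i}=n^{-(k-t_i)/2+o(b)}.
\]
Also $\binom nk\le(n/b)^k(eb/k)^k\le n^{k/2}e^b$. So the expected number of $k$-sets whose images have sizes $t_1$ and $t_2$ is at most $n^{z/2+o(b)}$. For each of them there are $\exp(\bigO(b\sqrt{\log n}))=n^{o(b)}$ choices of $\mathcal F$.

Given $I$, $\mathcal F$, and the maps, the variable $Y=|P\cap E(H)|$ is binomial with mean $p|P|=\bigO(b\log n)$. With $\theta=1/\log\log n$, Markov's inequality gives
\[
\Pr(Y\le M)\le\theta^{-M}\,\E\theta^Y\le\theta^{-M}e^{-(1-\theta)p|P|}=e^{-p|P|}n^{o(b)}.
\]
Under the first condition in~\eqref{eq:bad}, this is at most $n^{-z/2-\xi\tau b/2+o(b)}$. Summing over $k,t_1,t_2$, the expected number of pairs $(I,\mathcal F)$ satisfying~\eqref{eq:bad} is at most $n^{-\xi\tau b/2+o(b)}=o(1)$.
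\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Assume the conclusions of Lemmas~\ref{lem:typical}--\ref{lem:free}, and let $I$ be a small independent set of size $k\ge(1+\eps)b/\tau$. Write $z=z(I)$, $t_i=|\pi_i(I)|$, and $r_i=k-t_i$. Then
\begin{equation}\label{eq:identities}
k=r_1+r_2+z\qquad\text{and}\qquad t_1^2+t_2^2=r_1^2+r_2^2+2zk.
\end{equation}
Let $X_i=X(I)\cap W_i$. Let $h_i=\max_{x\in X_i}a_x$, attained at $x_i$. If $X_i$ is empty, take $h_i=0$ and any $x_i\in W_i$.

The set $B_i=\bigcup_{x\in X_i}N_H(x)$ has size $\bigO(n'p\sqrt{\log n})=o(b)$. The map $\pi_i$ sends $I_i=I\cap\bigcup_{x\in X_i}\Gamma(x)$ into $B_i$, so $t_i\le k-|I_i|+o(b)$. By Lemma~\ref{lem:closed}(i),
\begin{equation}\label{eq:h}
h_i\le\sum_{x\in X_i}a_x\le|I_i|+o(b)\le r_i+o(b).
\end{equation}
A pair in $\pi_2(I)$ that is not in $P(I)$ either lies in $B_2$ or is a projection of a pair in $\Gamma(x)\cap I$ for some $x\in X_1$. By~\eqref{eq:h}, the number of such pairs is at most $\frac12\sum_{x\in X_1}a_x^2+o(b^2)\le\frac12h_1r_1+o(b^2)$. The same holds with the indices exchanged, so
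\[
2|P(I)|\ge t_1^2+t_2^2-h_1r_1-h_2r_2-o(b^2).
\]
Comparing this with Lemma~\ref{lem:free} and using~\eqref{eq:identities}, we obtain
\[
2z\Bigl(k-\frac b\tau\Bigr)+\sum_{i=1}^2(r_i-h_i)^2+\sum_{i=1}^2h_i(r_i-h_i)\le o(b^2).
\]
Lemma~\ref{lem:free} also shows that $z\ge-o(b)$, and~\eqref{eq:h} shows that $r_i-h_i\ge-o(b)$. So every term on the left is at least $-o(b^2)$, and therefore every term is $o(b^2)$ in absolute value. As $k-b/\tau\ge\eps b/\tau$, it follows that $z=o(b)$ and $r_i=h_i+o(b)$. By~\eqref{eq:identities} we now have $k=h_1+h_2+o(b)$. Lemma~\ref{lem:typical}(b) then shows that all but $o(b)$ vertices of $I$ lie in $\Gamma(x_1)\cup\Gamma(x_2)$.

In particular $k\le(\tau+o(1))b$, so $G$ has no independent set of size $\lfloor3\tau b\rfloor$. Every non-empty independent set is therefore small, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
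Fix $\eps\in(0,1)$, and take $G$ satisfying Proposition~\ref{prop:structure} and Lemma~\ref{lem:typical}. Note that $n/b=\sqrt{n/\log n}$. Consider a proper colouring of $G$ with at most $3n/b$ colours, and suppose that exactly $s=\sigma n/b$ of its classes have size at least $(1+\eps)b/\tau$. Then $2ps=\tau\sigma$. By Proposition~\ref{prop:structure} and Lemma~\ref{lem:typical}(d), for large $n$ the number of vertices outside these classes is at least
\[
(e^{-\tau\sigma}-o(1))n-s\eps b\ge(e^{-\tau\sigma}-4\eps)n.
\]
The number of colours is therefore at least
\[
s+\frac{(e^{-\tau\sigma}-4\eps)n}{(1+\eps)b/\tau}\ge\bigl(\sigma+\tau e^{-\tau\sigma}-5\tau\eps\bigr)\frac nb.
\]
The minimum of $\sigma+\tau e^{-\tau\sigma}$ is $(1+2\log\tau)/\tau$, attained when $e^{\tau\sigma}=\tau^2$. This is less than $3$, so the restriction on the number of colours is harmless. As $\eps$ is arbitrary, we obtain triangle-free graphs with
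\begin{equation}\label{eq:lower}
\chi(G)\ge\Bigl(\frac{1+2\log\tau}\tau-o(1)\Bigr)\sqrt{\frac n{\log n}}.
\end{equation}
The choice $\tau=\sqrt e$ gives the first statement.

Each vertex $v$ has $N_G(v)\subseteq\Gamma(\pi_1(v))\cup\Gamma(\pi_2(v))$, so $G$ has at most $(\tau/2+o(1))nb$ edges. Given $m$, we can thus choose $n$ with $m=(\tau/2+o(1))nb$ so that $G$ has at most $m$ edges. Then $\log m=(3/2+o(1))\log n$ and
\[
\sqrt{\frac n{\log n}}=\biggl(\Bigl(\frac9{2\tau}\Bigr)^{1/3}+o(1)\biggr)\frac{m^{1/3}}{(\log m)^{2/3}}.
\]
Substituting into~\eqref{eq:lower} with $\tau=e^{1/4}$ gives the constant $\frac32\bigl(\frac9{2e}\bigr)^{1/3}=\bigl(\frac{243}{16e}\bigr)^{1/3}$.
\end{proof}

\section{Related research and open problems}\label{sec:further}

\subsection{The remaining gap}

Our upper and lower bounds solve the same optimisation problem, apart from the factor $2$ in the second term of~\eqref{eq:heuristic}. This is the factor that separates Shearer's bound from the independence number of a random graph, and it also separates the known bounds on $R(3,t)$. Campos et al.~\cite{CJMS25} conjectured that $R(3,t)=(1/2+o(1))t^2/\log t$, which says that the random behaviour is the extremal one. The analogous statement here is that Theorem~\ref{thm:lower} is sharp.

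\begin{conjecture}
$f(n)=(2/\sqrt e+o(1))\sqrt{n/\log n}$.
\end{conjecture}

An intermediate target is the constant $\sqrt2$ suggested in~\cite{CdKP20}, which lies between our two bounds and remains open.

\subsection{Hall ratio and fractional colouring}

The Hall ratio of $G$ is the maximum of $|G'|/\alpha(G')$ over its non-empty subgraphs $G'$. If the conjecture of Campos et al.\ holds, then the largest Hall ratio of an $n$-vertex triangle-free graph is $(1+o(1))\sqrt{n/\log n}$. By Theorem~\ref{thm:lower}, the Ramsey and $\chi$-Ramsey problems would then have different leading constants. It would be interesting to prove such a separation unconditionally, or to separate $f(n)$ from its fractional analogue.

\subsection{Spectral bounds}

Martinsson and Steiner~\cite{MS25} conjectured that a triangle-free graph with spectral radius $\lambda$ has chromatic number at most $(1+o(1))\lambda/\log\lambda$. When $\nu=0$, condition~\eqref{eq:condition} is satisfied by a positive eigenvector for $\lambda$. Proposition~\ref{prop:main} therefore colours almost all vertices with this many colours, provided that the entries of the eigenvector have bounded ratios and the graph has at most $\lambda^3$ vertices. Our argument does not settle the conjecture itself, since it needs these restrictions and a separate bound for the vertices left over.

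\end{document}
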